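\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\el}{\mathfrak{l}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\tg}{\mathfrak{t}}
\newcommand{\ug}{\mathfrak{u}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Zc}{\mathcal{Z}}
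\newcommand{\QS}{\mathcal{Q}^{\mathrm{spin}}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[{$[Q,R]=0$ without admissibility}]{Quantization commutes with reduction in the non-compact setting: discrete series without admissibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H\subset G$ be connected real reductive groups. We show that the multiplicity of any discrete series representation of $H$ in any discrete series representation of $G$ is the quantization of the corresponding reduced space. The restriction need not be admissible, and the reduced space need not be compact.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

Kirillov's orbit method \cite{Ki} attaches unitary representations of a Lie group $G$ to coadjoint orbits. It predicts that restriction to a closed subgroup $H$ is governed by the projection $\pr:\g^*\to\h^*$. If $\pi^G_\lambda$ and $\pi^H_\mu$ correspond to the orbits $G\cdot\lambda$ and $H\cdot\mu$, the multiplicity of $\pi^H_\mu$ in $\pi^G_\lambda$ should be obtained by quantizing the Marsden--Weinstein quotient
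\begin{equation}\label{eq:intro}
(G\cdot\lambda)_\mu:=\big(G\cdot\lambda\cap\pr^{-1}(H\cdot\mu)\big)/H .
\end{equation}

For compact groups this is an instance of the principle ``quantization commutes with reduction'' of Guillemin and Sternberg \cite{GS,MS}. For a discrete series representation of a reductive group and a compact subgroup $H$, see Paradan \cite{P03} and Duflo--Vergne \cite{DVe}. Hochs, Song and Wu \cite{HSW} treat the $K$-types of tempered representations.

For non-compact $H$, Paradan proved the principle for holomorphic discrete series, when $\h$ contains the element that defines the complex structure \cite[Theorem C]{P15}. He then extended it to all discrete series whose restriction is \emph{admissible}, that is, discrete with finite multiplicities \cite{Ko}. This last result, \cite[Theorem 1.2]{P19}, is the closest to ours. Admissibility is equivalent to the properness of $\pr$ on $G\cdot\lambda$ \cite{DVa,P19}, and it is a strong condition. It fails already for the tensor product of a holomorphic and an anti-holomorphic discrete series of $\mathrm{SL}_2(\R)$. Without it, the discrete spectrum is known for particular pairs, for instance by work of Repka \cite{Re} and He \cite{He}. There are also asymptotic results of Harris--Oshima \cite{HO} and Nelson--Venkatesh \cite{NV}.

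The aim of this paper is to remove the hypothesis of admissibility. As in \cite{P19}, we use Harish-Chandra parameters and $\mathrm{spin}^c$ quantization, and we desingularize (\ref{eq:intro}) by moving $\mu$ slightly.

\begin{theoA}
Let $H\subset G$ be connected real reductive groups with compact Cartan subgroups, such that $\h$ contains no non-zero ideal of $\g$. Let $\pi^G_\lambda$ and $\pi^H_\mu$ be any discrete series representations. Let $\mu'$ be a rational regular value of $\pr:G\cdot\lambda\to\h^*$, close enough to $\mu$ in the same Cartan subalgebra. Then $M=(G\cdot\lambda)_{\mu'}$ is naturally a quasi-projective K\"ahler orbifold. Its prequantum line bundle twisted by half-forms, $\LL$, is algebraic, has no higher cohomology, and
$$
\dim\Hom_H(\pi^H_\mu,\pi^G_\lambda)=\dim H^0(M,\LL)\quad\text{in }\N\cup\{\infty\}.
$$
If $(G\cdot\lambda)_\mu$ is compact, the multiplicity is finite and equal to the $\mathrm{spin}^c$ index $\QS((G\cdot\lambda)_\mu)$. If $(G\cdot\lambda)_\mu$ is empty, it is zero.
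\end{theoA}

The condition on ideals is only a normalization (Remark \ref{rem:ideal}). So Theorem A determines the discrete series that occur in $\pi^G_\lambda|_H$, with their multiplicities, for every pair $(G,H)$. We do not treat the continuous spectrum. Here is the plan of the paper.

In Section \ref{sec:ham} we study the reduced spaces $M_\nu=(G\cdot\nu\cap\h^\perp)/H$ of regular elliptic orbits. We show that they are quotients in the sense of geometric invariant theory. The tool is Kronheimer's hyperk\"ahler metric, used as in Vergne's proof of the Kostant--Sekiguchi correspondence \cite{Ve,Bi}. The case of polygons in Minkowski space appears in \cite{BFGM}.

In Section \ref{sec:QR} we deduce Theorem A from a statement on homogeneous spaces, where $H$ need not have a compact Cartan subgroup. If $Y$ acts on $W$ with real eigenvalues, let $\varrho_W(Y)$ be half the sum of their absolute values. We assume that
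\begin{equation}\label{eq:T}
\varrho_\h(Y)<\varrho_{\g/\h}(Y)\quad\text{for all non-zero }Y\in i\h_u,
\end{equation}
where $\h_u$ is a compact form of $\h_\C$. This is the strict Benoist--Kobayashi inequality \cite{BK,MO} for the complexified pair.

\begin{theoB}
Assume (\ref{eq:T}), and let $\pi_\lambda$ be a discrete series representation of $G$. For generic rational $\nu$ close to $\lambda$, the multiplicity of $\pi_\lambda$ in $L^2(G/H)$ is $\dim H^0(M_\nu,\LL_\lambda)$, and the higher cohomology vanishes. If $M_\lambda$ is compact, the multiplicity is $\QS(M_\lambda)$.
\end{theoB}

The link between analysis and algebraic geometry is the following result on the Harish-Chandra module $V_\lambda$ of $\pi_\lambda$.

\begin{theoC}
Assume (\ref{eq:T}). The Hermitian form $\int_H\langle\pi_\lambda(h)v,w\rangle\,dh$ is positive definite on the coinvariants $V_\lambda/\h_\C V_\lambda$.
\end{theoC}

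Section \ref{sec:dist} contains the main step, which is the positivity in Theorem C. We express the integral through a distribution on the flag variety, and we detect this distribution by stationary phase after translating $\lambda$.

\medskip

{\bf Notations.} The group $G$ is connected and reductive, with a compact Cartan subgroup $T$. It need not be linear, but it maps with finite kernel to a connected complex reductive group $G_\C$ with Lie algebra $\g_\C$. We fix a maximal compact subgroup $K\supset T$ and write $\g=\kk\oplus\p$. The Cartan involution is $\theta=\Ad(t_\theta)$ for some $t_\theta\in T$, which is central in $K$. Let $U\subset G_\C$ be the compact form with Lie algebra $\ug=\kk\oplus i\p$. An invariant scalar product on $\ug$ identifies $\g_\C$ with $\g_\C^*$. Weights are viewed as elements of $\tg^*$.

The subgroup $H$ is closed, connected and $\theta$-stable. We write $L=H\cap K$ and $\h=\el\oplus\q$. We assume that $\h_u=\el\oplus i\q$ is the Lie algebra of a compact connected subgroup $H_u\subset U$, with complexification $H_\C$. This is automatic if $H$ has a compact Cartan subgroup. Cohomology of coherent sheaves is algebraic.

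\section{Hamiltonian actions on elliptic orbits}\label{sec:ham}

\subsection{Reduced spaces}\label{sec:red}

Fix an open Weyl chamber $\Ch\subset\tg^*$ for the roots of $\g_\C$. Let $\rho=\rho_c+\rho_n$ be half the sum of the positive roots, split into its compact and non-compact parts. For $\nu\in\Ch$, the group $H$ acts properly on $G\cdot\nu\simeq G/T$, with moment map $\Phi=\pr|_{G\cdot\nu}$. We put $M_\nu=\Phi^{-1}(0)/H$. We call $\nu$ \emph{generic} if $H$ has finite stabilizers on $\Phi^{-1}(0)$. Then $M_\nu$ is a symplectic orbifold, possibly empty.

\begin{lem}
The generic elements contain a dense open subset of $\Ch$.
\end{lem}

\begin{proof}
If $g\nu\in\h^\perp$, then $\nu$ vanishes on the Lie algebra of the stabilizer $T\cap g^{-1}Hg$, which is a closed subgroup of $T$. So the non-generic set lies in a countable union of hyperplanes. As it is semi-algebraic, it is nowhere dense.
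\end{proof}

A \emph{Harish-Chandra parameter} is an element $\lambda\in\Ch$ such that $\lambda-\rho$ is a weight of $T$. The canonical bundle of the symplectic manifold $G\cdot\nu$ has weight $2\rho_n-2\rho_c$. So
$$
\LL_\lambda:=G\times_T\C_{\lambda+\rho_n-\rho_c}
$$
is the prequantum line bundle of $G\cdot\lambda$ twisted by half-forms. For generic $\nu$ it descends to an orbifold line bundle on $M_\nu$, still denoted $\LL_\lambda$. If $M_\nu$ is compact, let $\mathrm{RR}(M_\nu,\LL_\lambda)$ be the index of the Dolbeault--Dirac operator of a compatible almost complex structure. When $M_\lambda$ is compact we put
$$
\QS(M_\lambda):=\mathrm{RR}(M_\nu,\LL_\lambda),\qquad\nu\text{ generic, rational and close to }\lambda.
$$
Under (\ref{eq:T}), Proposition \ref{prop:var} and Theorem \ref{theo:main} show that this is well defined.

\subsection{The conormal model}

Let $X$ be the flag variety of $G_\C$, and let $x_0$ be the Borel subalgebra given by $\tg$ and the negative roots. Let $\Oc(\nu)$ be the homogeneous line bundle of weight $\nu$ at $x_0$. It is ample for $\nu\in\Ch$. The orbit $Q=K\cdot x_0$ is a connected component of the fixed point set of $t_\theta$. Consider its conormal bundle
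$$
E:=T^*_QX\subset T^*X .
$$
The canonical bundle of $E$ is the pull-back of $\Oc(2\rho_n-2\rho_c)$. We also write $\LL_\lambda$ for the pull-back to $E$ of the algebraic line bundle $K\times_T\C_{\lambda+\rho_n-\rho_c}$ on $Q$. On $E$, the algebraic moment map $\mathbf m:T^*X\to\g_\C^*$ annihilates $\kk$. We put
$$
\Zc:=\{z\in E\ |\ \langle\mathbf m(z),Y\rangle=0\text{ for all }Y\in\q\}.
$$

We use the following theorem \cite{Kr,Biq}; see also \cite[\S\S1.4, 2.2]{Bi}.

\begin{theo}[Kronheimer, Biquard]\label{theo:Kr}
Let $\nu\in\Ch$. Consider the $\ug$-valued solutions on $[0,\infty)$ of Nahm's equations $\dot A_1=[A_2,A_3]$ (and cyclic permutations) that converge to a $U$-conjugate of $(\nu,0,0)$. They form a hyperk\"ahler manifold $\mathcal N_\nu$, with complex structures $I_j$ and K\"ahler forms $\omega_j$. The group $U$ acts with moment maps $m_j=A_j(0)$. With suitable sign conventions:
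\begin{enumerate}
\item[a)] $(\mathcal N_\nu,I_1)$ is equivariantly isomorphic to $T^*X$, with $m_2+im_3=\mathbf m$. On the zero section, $m_1$ is the K\"ahler isomorphism $X\simeq U\cdot\nu$ sending $x_0$ to $\nu$.
\item[b)] $m_1+im_2$ is an isomorphism from $(\mathcal N_\nu,I_3,\omega_1+i\omega_2)$ onto the complex orbit $G_\C\cdot\nu$ with its Kirillov--Kostant--Souriau form.
\item[c)] The circle that rotates $(A_2,A_3)$ acts on $T^*X$ by homotheties. Its moment map for $\omega_1$ is $f=\frac12\int_0^\infty(|A_2|^2+|A_3|^2)$, which is a K\"ahler potential for $I_3$.
\end{enumerate}
\end{theo}

Let $m_j^H$ be the projection of $m_j$ on $\h_u$, and put
$$
\Sigma_\nu:=\{z\in E\ |\ m_1^H(z)=m_2^H(z)=m_3^H(z)=0\}\subset\Zc .
$$

\begin{prop}\label{prop:slice}
\begin{enumerate}
\item[a)] The map $m_1+im_2$ is a $K$-equivariant symplectomorphism from $(E,\omega_1)$ onto $G\cdot\nu$.
\item[b)] The function $f$ is proper on $\mathcal N_\nu$.
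\item[c)] We have $\Phi^{-1}(0)\simeq H\times_L\Sigma_\nu$, hence $M_\nu\simeq\Sigma_\nu/L$.
\end{enumerate}
\end{prop}

\begin{proof}
a) Consider the involution $\iota(z)=-t_\theta z$ of $T^*X$. The component of its fixed point set through $x_0$ is $E$. It transforms $(m_1,m_2,m_3)$ into $(\theta m_1,-\theta m_2,-\theta m_3)$. Hence on $G_\C\cdot\nu$ it is the conjugation with respect to $\g$, and the component of $G_\C\cdot\nu\cap\g$ through $\nu$ is $G\cdot\nu$. Note that on $E$ we have $m_1^H\in\el$, $m_2^H,m_3^H\in i\q$ and $\Phi=m_1^H+im_2^H$.

b) Along a solution, $A_1+iA_2$ is conjugate to $\nu$ and $A_2+iA_3$ is nilpotent. So $y:=|A_2|=|A_3|$ satisfies $|A_1|^2=|\nu|^2+y^2$, and Nahm's equations give $|\dot y|\le Cy(1+y)$. Since $y$ tends to $0$,
$$
f=\int_0^\infty y(s)^2\,ds\ \ge\ \frac1C\int_0^{|m_2|}\frac{y\,dy}{1+y}.
$$
Thus $m_1$ and $m_2$ are bounded where $f$ is bounded. We conclude because $G_\C\cdot\nu$ is closed.

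c) Let $Y\in\q$. Let $\eta$ and $\varsigma$ be the vector fields generated by $iY\in\h_u$ and by the circle. On the orbit, $Y$ generates $\pm I_3\eta$. Since the circle rotates $(m_2,m_3)$,
$$
df(I_3\eta)=\pm\omega_2(\varsigma,\eta)=\pm\langle m_3,iY\rangle .
$$
So for $x\in G\cdot\nu$, the critical points of $h\mapsto f(hx)$ on $L\backslash H$ are given by $m_3^H(hx)=0$. The second derivative along the geodesic $e^{sY}h$ is $|\eta|^2$. It is positive for $Y\ne0$, since stabilizers are compact. The function is also proper, so it has exactly one critical point, which is non-degenerate. Therefore $G\cdot\nu\simeq H\times_L\{z\in E\,|\,m_3^H(z)=0\}$. It remains to intersect with $\Phi^{-1}(0)$.
\end{proof}

\subsection{Stability}

Let $\nu\in\Ch$ be rational, and let $C$ be $L$ or $H_u$. A point of $T^*X$ is \emph{semistable} for $C_\C$ if some invariant section of some $\Oc(k\nu)$, $k>0$, does not vanish there. We may take the section homogeneous along the fibres. The next lemma adapts the Kempf--Ness theorem to the metric $\omega_1$; compare \cite{Ma}.

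\begin{lem}\label{lem:KN}
Let $m_1^C$ be the moment map of $C$ for $\omega_1$. Its zeros are semistable. The closure of a semistable $C_\C$-orbit contains a zero of $m_1^C$.
\end{lem}

\begin{proof}
The gradient flow of $f$ is $z\mapsto e^sz$, and the Lie derivative of $\omega_1$ along it is $2i\partial\bar\partial f$. Hence
$$
\omega_1=\omega_X+2i\partial\bar\partial\hat f,\qquad\hat f(z)=\int_{-\infty}^0f(e^sz)\,ds,
$$
where $\omega_X$ is the pull-back of the K\"ahler form of the zero section. Multiply the $U$-invariant norm on the pull-back of $\Oc(-k\nu)$ by $e^{k\hat f}$. The new norm has curvature form $k\omega_1$ and moment map $km_1$. So for a non-zero vector $\hat z$ over $z$, the function $g\mapsto\log\|g\hat z\|$ is convex on $C\backslash C_\C$. Its critical points are given by $m_1^C(gz)=0$.

If $m_1^C(z)=0$, the norm is bounded below on $C_\C\cdot\hat z$. Then $z$ is semistable by the Hilbert--Mumford criterion.

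Conversely, let $\sigma$ be a homogeneous invariant section with $\sigma(\hat z)=1$. Since $f$ is proper, $\hat f$ grows faster than any multiple of $\log|z|$. Since $\sigma$ has polynomial growth, the norm is proper on the closed invariant subset $\{\sigma=1\}$ of $\Oc(-k\nu)$. Its minimum on the closure of $C_\C\cdot\hat z$ lies over a zero of $m_1^C$.
\end{proof}

Let $E^{ss}_\nu$ and $\Zc^{ss}_\nu$ be the semistable loci for $L_\C$.

\begin{theo}\label{theo:GIT}
Let $\nu\in\Ch$ be generic and rational.
\begin{enumerate}
\item[a)] Along $\Zc^{ss}_\nu$, the $\dim\q$ equations of $\Zc$ in $E$ have independent differentials, and $L_\C$ has finite stabilizers.
\item[b)] The points of $\Zc^{ss}_\nu$ are semistable in $T^*X$ for $H_\C$.
\item[c)] We have $M_\nu\simeq\Zc^{ss}_\nu/L_\C$. This orbifold is projective over an affine variety, and its reduced symplectic form is K\"ahler. The two line bundles denoted $\LL_\lambda$ induce isomorphic smooth line bundles on it.
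\end{enumerate}
\end{theo}

\begin{proof}
Let $z\in\Sigma_\nu$, viewed in $G\cdot\nu$. Its stabilizer in $\h$ is zero, hence so are its stabilizers in $\h_\C$ (for the coadjoint action) and in $\h_u$. Therefore the hyperk\"ahler moment map $(m_1^H,m_2^H,m_3^H)$ is a submersion at $z$. Taking $\iota$-invariants, its restriction $E\to\el\oplus i\q\oplus i\q$ is a submersion at $z$. So a) holds on $L_\C\cdot\Sigma_\nu$.

By Lemma \ref{lem:KN}, $\Sigma_\nu\subset\Zc^{ss}_\nu$, and the closure of any orbit in $\Zc^{ss}_\nu$ meets $\Sigma_\nu$. The orbits through $\Sigma_\nu$ have maximal dimension, so $\Zc^{ss}_\nu=L_\C\cdot\Sigma_\nu$. This gives a), and b) follows from Lemma \ref{lem:KN} with $C=H_u$. By strict convexity, each orbit meets $\Sigma_\nu$ in a single $L$-orbit. So the quotient $\Zc^{ss}_\nu/L_\C$ is geometric and equals the K\"ahler quotient $\Sigma_\nu/L$. By Proposition \ref{prop:slice}, this is $M_\nu$ with its reduced form. Finally, the two line bundles are $K$-equivariant on $E\simeq G\cdot\nu$, and they agree on the equivariant deformation retract $Q$.
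\end{proof}

\begin{prop}\label{prop:var}
Let $\lambda\in\Ch$ be rational. If $M_\lambda$ is empty (resp.\ compact), then so is $M_\nu$ for every generic rational $\nu$ close enough to $\lambda$.
\end{prop}

\begin{proof}
By the Hilbert--Mumford criterion, semistability of a point of $E$ is expressed by closed conditions on $\nu$, taken from a finite list. So $\Zc^{ss}_\nu\subset\Zc^{ss}_\lambda$ for $\nu$ near $\lambda$. If $\Sigma_\lambda$ is empty, Lemma \ref{lem:KN} shows that $\Zc^{ss}_\lambda$ is empty.

If $\Sigma_\lambda$ is compact, the same lemma shows that every function in $\C[E]^L$ is bounded on $\Zc^{ss}_\lambda$. This set is stable under homotheties, so the homogeneous invariants of positive degree vanish on it. Hence the projective morphism $M_\nu\to\operatorname{Spec}\C[E]^L$ is constant.
\end{proof}

\section{Quantization commutes with reduction}\label{sec:QR}

From now on we assume (\ref{eq:T}). We choose $\varepsilon_0>0$ such that
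\begin{equation}\label{eq:eps}
\varrho_{\g/\h}(Y)-\varrho_\h(Y)\ge2\varepsilon_0|Y|\qquad(Y\in i\h_u).
\end{equation}

\subsection{Discrete series}

Let $\lambda\in\Ch$ be a Harish-Chandra parameter. Consider the twisted $\mathcal D$-module
$$
\mathcal V_\lambda=\mathcal H_Q^{\operatorname{codim}Q}\big(\Oc(\lambda-\rho)\big).
$$
If $G$ is not linear, $\Oc(\lambda-\rho)$ may exist only locally on $X$, up to roots of unity. This affects nothing below. The Harish-Chandra module of $\pi_\lambda$ is $V_\lambda=\Gamma(X,\mathcal V_\lambda)$; see \cite{HMSW}.

Filter $\mathcal V_\lambda$ by the order $p\ge0$ of normal derivatives. Its associated graded sheaf is the line bundle $\LL_\lambda$ on $E$. This filtration is the Hodge filtration, and $H^j(X,F_p\mathcal V_\lambda)=0$ for all $p$ and $j>0$ by \cite[Theorem 1.3]{DV}. Hence
\begin{equation}\label{eq:gr}
\gr V_\lambda=H^0(E,\LL_\lambda),\qquad H^j(E,\LL_\lambda)=0\quad(j>0).
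\end{equation}
For linear $G$, (\ref{eq:gr}) also follows from Grauert--Riemenschneider vanishing for $E\to\p_\C^*$, since $\lambda-\rho+2\rho_c$ is ample on $Q$. The space $F_0V_\lambda$ is the lowest $K$-type. We write $\sigma(v)\in H^0(E,\LL_\lambda)$ for the symbol of $v\in F_pV_\lambda$. An element $Y\in\g_\C$ acts on symbols by multiplication by $\langle\mathbf m,Y\rangle$.

\subsection{Periods}

Put $J(Y)=\det_\q(\sinh(\ad Y)/\ad Y)$ for $Y\in\q$. The Haar measure of $H=\exp(\q)L$ is $J(Y)\,dY\,dl$, and $J(Y)\le e^{\varrho_\h(Y)}$. The $K$-finite matrix coefficients of $\pi_\lambda$ are dominated by Harish-Chandra's function $\Xi$. Moreover $\Xi(e^Y)\le C(1+|Y|)^Ce^{-\varrho_\g(Y)/2}$; see \cite{Wa}. By (\ref{eq:eps}), $\Xi$ is integrable on $H$. So the period
$$
\Pc(v,w):=\int_H\langle\pi_\lambda(h)v,w\rangle\,dh\qquad(v,w\in V_\lambda)
$$
converges absolutely. It vanishes for $v\in\h_\C V_\lambda$. The following lemma is of a well-known type (compare \cite{SaV}). It is proved in the Appendix.

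\begin{lem}\label{lem:period}
The form $\Pc$ is positive semi-definite. Its rank, in $\N\cup\{\infty\}$, is the multiplicity of $\pi_\lambda$ in $L^2(G/H)$.
\end{lem}

The next result is the heart of the paper. Its proof occupies Section \ref{sec:dist}.

\begin{theo}\label{theo:pos}
Let $\nu\in\Ch$ be generic and rational. Let $v\in F_pV_\lambda$ be $L$-invariant. If $\sigma(v)$ does not vanish identically on $\Zc^{ss}_\nu$, then $\Pc(v,v)>0$.
\end{theo}

\subsection{Sections over the reduced space}

We recall Teleman's quantization theorem \cite{Te}, in the form given in \cite{HL} for smooth varieties that are projective over an affine variety. It is applied to $\mathcal D$-modules in a related way in \cite{MN}.

The complement of $E^{ss}_\nu$ in $E$ is a finite union of smooth strata. Each stratum comes with a one-parameter subgroup $\beta\in i\el$ and a set of $\beta$-fixed points $z$, at which $\beta$ has negative weight on $\Oc(\nu)$. Let $\tau$ be the trace of $\beta$ on $T_zE$. The weight of $\beta$ on the determinant of the conormal space to the stratum is
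$$
\eta_\beta=\varrho_{T_zE}(\beta)-\tfrac12\tau-\varrho_\el(\beta).
$$
Suppose that, for every stratum, the weights of $\beta$ on an equivariant vector bundle $\mathcal W$ at these points are $<\eta_\beta$. Then the theorem says that the restriction $H^*(E,\mathcal W)^L\to H^*(E^{ss}_\nu,\mathcal W)^L$ is an isomorphism.

\begin{prop}\label{prop:koszul}
Let $\nu\in\Ch$ be generic and rational, with $|\nu-\lambda|\le\varepsilon_0$. Then $H^j(M_\nu,\LL_\lambda)=0$ for $j>0$. The restriction map
$$
\mathbf r:H^0(E,\LL_\lambda)^L\longrightarrow H^0(\Zc^{ss}_\nu,\LL_\lambda)^L=H^0(M_\nu,\LL_\lambda)
$$
is onto, and its kernel is $\big(\q_\C\cdot H^0(E,\LL_\lambda)\big)^L$.
\end{prop}

\begin{proof}
We check the weight condition for $\mathcal W=\bigwedge^i\q_\C\otimes\LL_\lambda$. Let $z$ lie over $x\in Q$. The weights of $\beta$ on $T_zE$ are those on $T_xQ$ and on the conormal space at $x$. Up to sign, these are the weights on $T_xX$. Hence $\varrho_{T_zE}(\beta)=\frac12\varrho_\g(\beta)$.

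The weight on $\LL_\lambda$ is $w-\frac12\tau$, where $w$ is the weight on $\Oc(\lambda)$. The weight on $\Oc(\nu)$ is negative, so $w<\varepsilon_0|\beta|$. The weights on $\bigwedge^i\q_\C$ are at most $\varrho_\q(\beta)$. By (\ref{eq:eps}),
$$
\eta_\beta-\big(w-\tfrac12\tau+\varrho_\q(\beta)\big)=\tfrac12\big(\varrho_{\g/\h}(\beta)-\varrho_\h(\beta)\big)-w>0 .
$$

It follows that the Koszul complex $\bigwedge^\bullet\q_\C\otimes\LL_\lambda$ of the equations of $\Zc$ has the same invariant hypercohomology on $E$ and on $E^{ss}_\nu$. On $E$, by (\ref{eq:gr}), this hypercohomology lies in degrees $\le0$. In degree $0$ it is the quotient of $H^0(E,\LL_\lambda)^L$ by $(\q_\C\cdot H^0(E,\LL_\lambda))^L$. On $E^{ss}_\nu$ the complex resolves $\LL_\lambda|_{\Zc^{ss}_\nu}$, by Theorem \ref{theo:GIT} a). So there the hypercohomology is $H^*(M_\nu,\LL_\lambda)$. Comparing the two gives the result.
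\end{proof}

\subsection{Multiplicities in $L^2(G/H)$}

The following statement, together with Proposition \ref{prop:var}, contains Theorems B and C.

\begin{theo}\label{theo:main}
Let $\nu\in\Ch$ be generic and rational, with $|\nu-\lambda|\le\varepsilon_0$. The radical of $\Pc$ is $\h_\C V_\lambda$, and
$$
\dim\Hom_G\big(\pi_\lambda,L^2(G/H)\big)=\dim V_\lambda/\h_\C V_\lambda=\dim H^0(M_\nu,\LL_\lambda).
$$
If $M_\nu$ is compact, this number is finite and equals $\mathrm{RR}(M_\nu,\LL_\lambda)$.
\end{theo}

\begin{proof}
Since $L$ is connected, $V_\lambda/\h_\C V_\lambda=V_\lambda^L/\mathcal I$ with $\mathcal I=(\q_\C V_\lambda)^L$. Let $\mathcal R\supset\mathcal I$ be the radical of $\Pc$ on $V_\lambda^L$. Inside $\gr V_\lambda^L=H^0(E,\LL_\lambda)^L$ we have
$$
\ker\mathbf r\ \subset\ \gr\mathcal I\ \subset\ \gr\mathcal R\ \subset\ \ker\mathbf r .
$$
The first inclusion follows from Proposition \ref{prop:koszul}, by lifting symbols and averaging over $L$. The last one is Theorem \ref{theo:pos}. Hence $\mathcal I=\mathcal R$ and $\gr(V_\lambda^L/\mathcal I)\simeq H^0(M_\nu,\LL_\lambda)$. Lemma \ref{lem:period} now gives the equalities.

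If $M_\nu$ is compact, it is projective, and $\mathrm{RR}(M_\nu,\LL_\lambda)$ is the Euler characteristic of $\LL_\lambda$. The higher cohomology vanishes by Proposition \ref{prop:koszul}.
\end{proof}

\begin{rem}
A non-compact connected component of $M_\nu$ carries a non-constant regular function. So it contributes $0$ or $\infty$ to the multiplicity. Thus the multiplicity is infinite if and only if $\LL_\lambda$ has a non-zero section on a non-compact component.
\end{rem}

\subsection{Restriction to a reductive subgroup}

In this subsection, (\ref{eq:T}) is applied to $(G\times H,H)$ and is not assumed for $(G,H)$.

\begin{proof}[Proof of Theorem A]
Put $\mathbf G=G\times H$ and embed $H$ diagonally. As an $\h$-module, $(\g\oplus\h)/\h\simeq\g$. So (\ref{eq:T}) for $(\mathbf G,H)$ says that $\varrho_{\g/\h}(Y)>0$ for all non-zero $Y\in i\h_u$. The kernel of the action of $\h$ on $\g/\h\simeq\h^\perp$ is an ideal of $\h$ that commutes with $\h^\perp$. It is therefore an ideal of $\g$, hence zero. So the condition holds.

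The representation $\pi^G_\lambda\boxtimes(\pi^H_\mu)^*$ is the discrete series of $\mathbf G$ with parameter $(\lambda,-\mu)$. By the Plancherel theorem for $G$, its multiplicity in $L^2(\mathbf G/H)=L^2(G)$ is $\dim\Hom_H(\pi^H_\mu,\pi^G_\lambda)$. Moreover $M_{(\lambda,-\mu')}=(G\cdot\lambda)_{\mu'}$, and $(\lambda,-\mu')$ is generic exactly when $\mu'$ is a regular value. Rational regular values are dense, by Sard's theorem and semi-algebraicity. We conclude by Theorems \ref{theo:GIT} and \ref{theo:main} and Propositions \ref{prop:var} and \ref{prop:koszul}, with $\LL=\LL_{(\lambda,-\mu)}$.
\end{proof}

\begin{rem}\label{rem:ideal}
In general, let $\g_0$ be the largest ideal of $\g$ contained in $\h$. Up to finite covers, $G=G_0\times G_1$ and $H=G_0\times H_1$, and Theorem A applies to $(G_1,H_1)$. If the $G_0$-orbits of $\lambda$ and $\mu$ differ, the multiplicity is zero and the reduced space is empty. Otherwise both are those of the pair $(G_1,H_1)$.
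\end{rem}

\begin{coro}
If the multiplicity of $\pi^H_\mu$ in $\pi^G_\lambda$ is finite, every $(\h,L)$-morphism $V^G_\lambda\to V^H_\mu$ extends to a bounded intertwining operator of Hilbert spaces.
\end{coro}

\begin{proof}
The space of these morphisms is dual to the coinvariants of the Harish-Chandra module of $\pi^G_\lambda\boxtimes(\pi^H_\mu)^*$. By Theorem \ref{theo:main} and Remark \ref{rem:ideal}, it has the same finite dimension as its subspace $\Hom_H(\pi^G_\lambda,\pi^H_\mu)$.
\end{proof}

We illustrate Theorem A with two known families.

\begin{exam}
Let $H=\mathrm{SL}_2(\R)$, and let $D^\pm_a$ be its discrete series with lowest $L$-type $\pm a$. We look for $D^+_c$ in
$$
D^+_{a_1}\otimes\cdots\otimes D^+_{a_r}\otimes D^-_{b_1}\otimes\cdots\otimes D^-_{b_s},\qquad r,s\ge1,
$$
which is never admissible. Put $2e=\sum a_i-\sum b_j-c$. Here $E=\C^r\times\C^{s+1}$ and $\Zc=\C^{r-1}\times\C^s$, and the circle $L$ acts on the two factors with opposite weights. For $r=1$ and $e\in\N$ we get $M=\mathbb P^{s-1}$, and the multiplicity is $\binom{e+s-1}{s-1}$. For $r\ge2$ and $e\in\mathbb Z$ it is infinite. This agrees with \cite{Re}.
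\end{exam}

\begin{exam}
Let $G=\mathrm U(p,q)$ and $H=\mathrm U(p-1,q)$. A point of $G\cdot\lambda\cap\pr^{-1}(\mu)$ is a bordered diagonal matrix. Its characteristic polynomial determines the corner entry and the moduli of the other border entries. These moduli are non-zero, because $\lambda_i-\mu_j\in\frac12+\mathbb Z$. So the reduced space is empty or a point with trivial stabilizer. Hence $\pi^H_\mu$ occurs in $\pi^G_\lambda$ if and only if $\mu\in\pr(G\cdot\lambda)$, and then exactly once. This is the orbit form of He's theorem \cite{He}.
\end{exam}

\section{Distributions on the flag variety}\label{sec:dist}

This section proves Theorem \ref{theo:pos}. We write $\Uc$ for the enveloping algebra of $\g_\C$, and $\Uc_r$ for its standard filtration.

\subsection{Matrix coefficients}

Let $\mathcal T_\lambda$ be the space of smooth sections of $|\Oc(-\lambda-\rho)|^2$. It is a spherical principal series representation of $G_\C$, with a positive $U$-invariant vector $\varphi_\lambda$. Since $\lambda$ is dominant, the translates of $\varphi_\lambda$ span a dense subspace. This is the injectivity of the Poisson transform \cite{Hel}. The dual of $\mathcal T_\lambda$ is the space of distribution sections of $|\Oc(\lambda-\rho)|^2$.

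We use the polarization $\gamma$ of $\mathcal V_\lambda$, following Schmid and Vilonen \cite{SV}. Take local coordinates $(x',x'')$ with $Q=\{x''=0\}$. Sections of $\mathcal V_\lambda$ are written $v=\sum v_\alpha(x')\partial_{x''}^\alpha\delta$, where $\delta$ is the standard generator. Then
\begin{equation}\label{eq:gamma}
\gamma(v,w)=\sum_{\alpha,\alpha'}v_\alpha\overline{w_{\alpha'}}\ \partial^\alpha_{x''}\bar\partial^{\alpha'}_{x''}\delta_Q ,
\end{equation}
where $\delta_Q$ is the Dirac mass in $x''$. This defines a $K$-equivariant sesquilinear map from $V_\lambda\times V_\lambda$ to the dual of $\mathcal T_\lambda$. For holomorphic differential operators $D,D'$ we have $\gamma(Dv,D'w)=D\overline{D'}\gamma(v,w)$.

Let $\vartheta$ be the multiple of $\pi_\lambda(t_\theta)$ that is the identity on $F_0V_\lambda$. The next lemma is a form of Flensted-Jensen's duality \cite{FJ}.

\begin{lem}\label{lem:FJ}
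For a suitable normalization of the unitary structure, and for all $g\in G$ and $D,D'\in\Uc$,
$$
\big\langle D\overline{D'}\,g\gamma(v,w),\varphi_\lambda\big\rangle=\big\langle D\pi_\lambda(g)v,\ \vartheta D'\pi_\lambda(g)w\big\rangle .
$$
\end{lem}

\begin{proof}
The forms $\langle\gamma(v,w),\varphi_\lambda\rangle$ and $\langle v,\vartheta w\rangle$ are $\ug$-invariant and positive on $F_0V_\lambda$. By Schur's lemma they agree after normalization. An element $Y\in\g$ sends $\gamma(v,w)$ to $\gamma(Yv,w)+\gamma(v,Yw)$. So the two sides of the formula have the same Taylor series at $g=1$. Both are real analytic in $g$.
\end{proof}

Let $(e_j)$ be an orthonormal basis of $F_0V_\lambda$. Then $\gamma_0=\sum_j\gamma(e_j,e_j)$ is a $K$-invariant positive measure on $Q$. For $Y\in\p$, Lemma \ref{lem:FJ} gives
$$
\psi_\lambda(Y):=\langle e^Y\gamma_0,\varphi_\lambda\rangle=\sum_j\langle\pi_\lambda(e^{2Y})e_j,e_j\rangle .
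$$
In particular $\psi_\lambda(Y)J(2Y)$ is positive and integrable on $\q$.

\begin{lem}\label{lem:est}
\begin{enumerate}
\item[a)] If $v\in\Uc_rF_0V_\lambda$, there is a constant $C$ such that
$$|\langle e^Y\gamma(v,v),\varphi\rangle|\le C\,\|\varphi/\varphi_\lambda\|_{C^{2r}}\,\psi_\lambda(Y)\qquad(Y\in\p,\ \varphi\in\mathcal T_\lambda).$$
\item[b)] Let $\nu\in\Ch$ be a weight of $G_\C$. There is $c_0>0$ such that, for every $k\in\N$, we have $\psi_{\lambda+k\nu}(Y)\le C_k\,e^{-c_0k|Y|}\psi_\lambda(Y)$ on $\p$.
\end{enumerate}
\end{lem}

\begin{proof}
a) Write $e^Y=\kappa a\kappa^{-1}$, with $\kappa\in K$ and $a$ in the closed positive chamber of an Iwasawa decomposition $\g=\mathfrak n^-\oplus\mathfrak a\oplus\kk$. By Poincar\'e--Birkhoff--Witt, $\Uc_rF_0V_\lambda=\Uc_r(\mathfrak n^-\oplus\mathfrak a)F_0V_\lambda$. So $\kappa^{-1}v=\sum D_je_j$ with $D_j$ bounded in $\Uc_r(\mathfrak n^-\oplus\mathfrak a)$. The elements $D_j^a=\Ad(a)D_j$ are then also bounded, and
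$$
e^Y\gamma(v,v)=\kappa\sum_{i,j}D_i^a\,\overline{D_j^a}\ a\gamma(e_i,e_j).
$$
Each $\gamma(e_i,e_j)$ is a measure dominated by $\gamma_0$, and $\langle a\gamma_0,\varphi_\lambda\rangle=\psi_\lambda(Y)$. This proves a).

b) Up to a constant, $\psi_\lambda(Y)$ is the average of $e^{-Y}\varphi_\lambda/\varphi_\lambda$ over $Q$. Embed $X$ in a projective space by $\Oc(\nu)$, and let $\mathbf e$ be a unit vector over $q\in Q$. Replacing $\lambda$ by $\lambda+k\nu$ multiplies the integrand at $q$ by $\|e^Y\mathbf e\|^{-2k}$. Since $\mathbf e$ is an eigenvector of $t_\theta$, we have $\|e^Y\mathbf e\|=\|e^{-Y}\mathbf e\|$. By Jensen's inequality,
$$
\|e^Y\mathbf e\|^2=(\cosh(2Y)\mathbf e,\mathbf e)\ge\cosh(2\|Y\mathbf e\|).
$$
The stabilizer of $q$ in $\g$ lies in $\kk$. So $Y\mathbf e\ne0$ for $Y\neq 0$, and $2\|Y\mathbf e\|\ge c_0|Y|$ by compactness.
\end{proof}

\subsection{Averaging and translation}

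For $v\in V_\lambda^L$ we define
$$
\Theta_v:=\int_{H_u}\int_\q u\,e^Y\gamma(v,v)\,J(2Y)\,dY\,du .
$$
Since $V_\lambda=\Uc F_0V_\lambda$, Lemma \ref{lem:est} a) shows that the integral converges weakly to a distribution.

\begin{lem}\label{lem:zero}
If $\Pc(v,v)=0$, then $\Theta_v=0$.
\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality, $\Pc(v,\cdot)=0$. Let $D,D'\in\Uc$. Let $\dagger$ be the antilinear anti-automorphism of $\Uc$ equal to $-1$ on $\ug$. The element
$$
D_0=\int_{H_u}\Ad(u^{-1})(D'^\dagger D)\,du
$$
commutes with $H$. The $U$-invariance of $\varphi_\lambda$ and Lemma \ref{lem:FJ} give
\begin{align*}
\langle D\overline{D'}\Theta_v,\varphi_\lambda\rangle
&=\int_\q\langle D_0\pi_\lambda(e^Y)v,\vartheta\pi_\lambda(e^Y)v\rangle J(2Y)\,dY\\
&=\int_\q\langle\pi_\lambda(e^{2Y})v,D_0^*\vartheta v\rangle J(2Y)\,dY
=2^{-\dim\q}\,\Pc(v,D_0^*\vartheta v)=0 .
\end{align*}
Here $D_0^*\in\Uc$ is the adjoint for the unitary structure. So the real analytic function $g\mapsto\langle\Theta_v,g\varphi_\lambda\rangle$ on $G_\C$ has zero Taylor series at $1$, and it vanishes identically. We conclude by the density of the span of the $g\varphi_\lambda$.
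\end{proof}

Now let $v\in F_pV_\lambda^L$ and $z\in\Zc^{ss}_\nu$ satisfy $\sigma(v)(z)\ne0$. We must show that $\Theta_v\ne0$. Fix $r\ge p$ with $v\in\Uc_rF_0V_\lambda$.

The variety $T^*X$ is closed in $X\times\g_\C^*$. By Theorem \ref{theo:GIT} b), after replacing $\nu$ by a multiple, there is an $H_\C$-invariant element of some $H^0(X,\Oc(\nu))\otimes S^d(\g_\C)$ that does not vanish at $z$. By symmetrization it is the symbol $\sigma(b)$ of an $H_\C$-invariant element
$$
b=\sum s_iD_i\in H^0(X,\Oc(\nu))\otimes\Uc_d .
$$
This is a differential operator that commutes with $H_\C$ and raises the parameter by $\nu$. Put
$$
\lambda_k=\lambda+k\nu,\qquad p_k=p+kd,\qquad v_k=b^kv\in F_{p_k}V_{\lambda_k}^L .
$$
Then
\begin{equation}\label{eq:vk}
\sigma(v_k)=\sigma(b)^k\sigma(v),\qquad v_k\in\Uc_{r+kd}F_0V_{\lambda_k},\qquad\Theta_{v_k}=(b\bar b)^k\Theta_v .
\end{equation}
The middle relation follows from the Leibniz rule, since multiplication by a section of $\Oc(\nu)$ preserves $F_0$. So it suffices to find one $k$ with $\Theta_{v_k}\ne0$.

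\subsection{Choice of a phase}

Consider the smooth variety $\mathcal Y=H_\C\times_{L_\C}Q$, of complex dimension $N$, and the map $\mathbf a:\mathcal Y\to X$ given by $[h,q]\mapsto hq$. Here we identify $L_\C$ with its image in $H_\C$. By Mostow's decomposition, the map
$$
\Omega:=H_u\times\q\times Q\longrightarrow\mathcal Y,\qquad(u,Y,q)\longmapsto[ue^Y,q],
$$
is a fibration whose fibres are the $L$-orbits.

Let $W\subset T^*X$ be the $H_\C$-stable open set where $\sigma(b)\ne0$. A covector $\xi$ at $hq$ annihilates the image of $d\mathbf a$ if and only if $h^{-1}\xi\in\Zc$. So the pairs $(y,\xi)$ with $\xi\in W\cap T^*_{\mathbf a(y)}X$ and $\xi\circ d\mathbf a=0$ form the variety
$$
\Gamma=H_\C\times_{L_\C}(\Zc\cap W).
$$
Since $\Zc\cap W\subset\Zc^{ss}_\nu$, Theorem \ref{theo:GIT} a) shows that $\Gamma$ is cut out transversally. Hence it is smooth of dimension $n=\dim X$, and $\Gamma\to T^*X$ is a Lagrangian immersion. For a holomorphic function $S$ on an open subset of $X$, the critical points of $S\circ\mathbf a$ at which $dS\in W$ correspond to the intersections of $\Gamma$ with the graph of $dS$. Non-degenerate critical points correspond to transversal intersections.

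Take a big cell $\C^n\subset X$ containing the base point of $z$. Choose a quadratic polynomial $S$ such that the graph of $dS$ meets $\Gamma$ transversally at $[1,z]$. Then add to $S$ a small generic linear form. This intersection point persists. By generic smoothness of the map $(y,\xi)\mapsto\xi-dS$ between $n$-dimensional varieties, all the intersections are now transversal, and they are finite in number. We have obtained the following data, which do not depend on $k$.
\begin{itemize}
\item A polynomial $S$, and a small closed ball $\mathcal B\subset\C^n$ with centre $x$, such that $dS(\mathcal B)\subset W$. We normalize $S(x)=0$.
\item The critical points of $S\circ\mathbf a$ in $\mathbf a^{-1}(\mathcal B)$ are finitely many points $[h_i,q_i]$. They are non-degenerate and lie over $x$.
\item The section $\sigma(v)$ is non-zero at one at least of the points $z_i=h_i^{-1}dS(x)$ of $\Zc\cap W$.
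\end{itemize}

\subsection{Proof of Theorem \ref{theo:pos}}

Let $\chi\ge0$ be a smooth function supported in $\mathcal B$, with $\chi(x)=1$. We test $\Theta_{v_k}$ against
$$
\varphi_R=e^{iR\operatorname{Re}S}\,\chi\,\varphi_{\lambda_k},\qquad R\to\infty .
$$
By (\ref{eq:gamma}), we have $\langle\gamma(v_k,v_k),\varphi\rangle=\int_Q\Delta(\varphi/\varphi_{\lambda_k})\,dq$ for a differential operator $\Delta$ of order $2p_k$ on $X$. After averaging we may assume that $\Delta$ is $L$-invariant. Put $\Psi(u,Y,q)=\operatorname{Re}S(ue^Yq)$. Then
$$
\langle ue^Y\gamma(v_k,v_k),\varphi_R\rangle\,J(2Y)=\int_Qe^{iR\Psi}\sum_{l\le2p_k}R^l\alpha_l(u,Y,q)\,dq .
$$
The amplitudes $\alpha_l$ are smooth functions on $\mathcal Y$, supported in $\mathbf a^{-1}(\mathcal B)$. By (\ref{eq:gamma}), the value of $\alpha_{2p_k}$ at the $i$-th critical point is a positive multiple of $(-1)^{p_k}|\sigma(v_k)(z_i)|^2$.

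Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Choose $r_0$ such that the critical points lie in $|Y|<r_0$. Let $\varepsilon>0$, to be fixed below. We write $\langle\Theta_{v_k},\varphi_R\rangle=\mathbf I_1+\mathbf I_2+\mathbf I_3$ by inserting the three cut-off functions
$$
\zeta(|Y|-r_0),\qquad\zeta(|Y|-\varepsilon\log R)-\zeta(|Y|-r_0),\qquad1-\zeta(|Y|-\varepsilon\log R).
$$

\emph{The term $\mathbf I_1$.} This is a compactly supported oscillatory integral on $\mathcal Y$. The phase is the real part of a holomorphic function, so its Hessians have signature zero. All critical values are zero. So the contributions of the critical points have the same sign. By (\ref{eq:vk}), one of them is non-zero. The stationary phase formula gives
$$
\mathbf I_1=(-1)^{p_k}R^{2p_k-N}\big(c_k+O(R^{-1})\big),\qquad c_k>0 .
$$

\emph{The term $\mathbf I_2$.} We work on $\Omega$, with the flat metric on $\q$. Below, $C$ denotes constants independent of $k$ and $j$. The derivatives of order $j$ of the map $(u,Y,x')\mapsto ue^Yx'$ from $H_u\times\q\times X$ to $X$ are $O(e^{Cj|Y|})$. The function $(ue^Y)^{-1}\varphi_{\lambda_k}/\varphi_{\lambda_k}$ is a product of real powers of norms $\|e^Y\mathbf e\|$ in fixed finite-dimensional representations, and only the exponents depend on $k$. Hence the derivatives of order $j$ satisfy
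$$
\partial^j\Psi=O(e^{Cj|Y|}),\qquad\partial^j\alpha_l=O(e^{(C_k+Cj)|Y|}).
$$

In the variables $(u,e^Y,q)$, both $\Psi$ and the closed set $\mathbf a^{-1}(\mathcal B)$ are semi-algebraic. A continuous semi-algebraic function on a closed semi-algebraic set has polynomial growth \cite[\S2.6]{BCR}. We apply this to $|d\Psi|^{-1}$, outside a small semi-algebraic neighbourhood of the critical set. The flat metric and the metric induced by matrices differ by a factor $O(e^{C|Y|})$. We get
$$
|d\Psi|\ge C^{-1}e^{-C|Y|}\qquad\text{on }\mathbf a^{-1}(\mathcal B)\cap\{|Y|\ge r_0\}.
$$
Integrate by parts $j$ times with the vector field $\nabla\Psi/|\nabla\Psi|^2$. The integrand becomes $O(R^{2p_k-j}e^{(C_k+C'j)|Y|})$, with $C'$ independent of $k$ and $j$. We now fix $\varepsilon=1/(2C')$. Since $|Y|\le\varepsilon\log R+1$ on the support, each integration gains $R^{-1/2}$. Thus $\mathbf I_2=O(R^{-\infty})$ for every $k$.

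\emph{The term $\mathbf I_3$.} We have $\|\varphi_R/\varphi_{\lambda_k}\|_{C^j}=O(R^j)$. By (\ref{eq:vk}) and both parts of Lemma \ref{lem:est},
$$
|\mathbf I_3|\le C_kR^{2(r+kd)}\int_{|Y|\ge\varepsilon\log R}e^{-c_0k|Y|}\psi_\lambda(Y)J(2Y)\,dY=O\big(R^{2p_k+2(r-p)-\varepsilon c_0k}\big).
$$

The numbers $r$, $p$, $N$, $\varepsilon$ and $c_0$ do not depend on $k$. Choose $k$ with $\varepsilon c_0k>2(r-p)+N$. Then $\mathbf I_1$ dominates as $R\to\infty$, so $\Theta_{v_k}\ne0$. By (\ref{eq:vk}), $\Theta_v\ne0$. Lemma \ref{lem:zero} gives $\Pc(v,v)>0$. \qed

\section{Appendix: proof of Lemma \ref{lem:period}}

For a function $c$ on $G$, put $c^H(gH)=\int_Hc(gh)\,dh$. Whenever the integrals converge absolutely,
\begin{equation}\label{eq:unfold}
\langle c_1^H,c_2^H\rangle_{L^2(G/H)}=\int_H\int_Gc_1(gh)\overline{c_2(g)}\,dg\,dh .
\end{equation}
Let $\Xi_j(g)=\Xi(g)(1+\log\|g\|)^{-j}$, with $j$ so large that $\Xi\,\Xi_j$ is integrable on $G$. Since $\int_K\Xi(g\kappa h)\,d\kappa=\Xi(g)\Xi(h)$, the inner integral in (\ref{eq:unfold}) is $O(\Xi(h))$ when $c_1=c_2=\Xi_j$. So $c^H\in L^2(G/H)$ whenever $c=O(\Xi_j)$.

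By Harish-Chandra's estimates \cite{Wa}, this applies to $c_{w,v}(g)=\langle w,\pi_\lambda(g)v\rangle$ for $v,w\in V_\lambda$, and to its translates. Let $d_\lambda$ be the formal degree. Schur orthogonality and (\ref{eq:unfold}) give
$$
\langle c^H_{w,v},c^H_{w',v'}\rangle=d_\lambda^{-1}\langle w,w'\rangle\,\overline{\Pc(v,v')} .
$$
So $\Pc\ge0$, and $w\mapsto c^H_{w,v}$ extends to an intertwining operator $\mathbf j_v:\pi_\lambda\to L^2(G/H)$. The $\mathbf j_v$ span a space whose dimension is the rank of $\Pc$. It remains to show that this space is dense in $\Hom_G(\pi_\lambda,L^2(G/H))$.

Let $\mathbf j$ be orthogonal to all the $\mathbf j_v$. Fix a unit vector $w\in V_\lambda$, and put $e=d_\lambda c_{w,w}$. Let $\phi\in C_c(G)$ be right $K$-finite. Then $e*\phi=c_{w,v}$ for some $v\in V_\lambda$, and $|e|*|\phi|=O(\Xi_j)$. By Fubini's theorem and Schur orthogonality,
$$
0=\langle\mathbf jw,(e*\phi)^H\rangle=\int_G\overline{e(g)}\,\langle w,\pi_\lambda(g)\mathbf j^*\phi^H\rangle\,dg=\langle\mathbf jw,\phi^H\rangle .
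$$
Right $K$-finite functions approximate any element of $C_c(G)$ uniformly, with supports in a fixed compact set. So the $\phi^H$ are dense in $L^2(G/H)$. Hence $\mathbf jw=0$, and $\mathbf j=0$. \qed

{\small
\begin{thebibliography}{99}

\bibitem{BK} Y. Benoist and T. Kobayashi, \emph{Tempered reductive homogeneous spaces}, J. Eur. Math. Soc. 17 (2015).

\bibitem{Bi} R. Bielawski, \emph{Lie groups, Nahm's equations and hyperk\"ahler manifolds}, arXiv:math/0509515.

\bibitem{Biq} O. Biquard, \emph{Sur les \'equations de Nahm et la structure de Poisson des alg\`ebres de Lie semi-simples complexes}, Math. Ann. 304 (1996).

\bibitem{BFGM} I. Biswas, C. Florentino, L. Godinho and A. Mandini, \emph{Polygons in Minkowski three space and parabolic Higgs bundles of rank two on $\mathbb{CP}^1$}, arXiv:1206.1720.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

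\bibitem{DV} D. Davis and K. Vilonen, \emph{Unitary representations of real groups and localization theory for Hodge modules}, arXiv:2309.13215.

\bibitem{DVa} M. Duflo and J. Vargas, \emph{Branching laws for square integrable representations}, Proc. Japan Acad. Ser. A 86 (2010).

\bibitem{DVe} M. Duflo and M. Vergne, \emph{Kirillov's formula and Guillemin--Sternberg conjecture}, C. R. Math. Acad. Sci. Paris 349 (2011).

\bibitem{FJ} M. Flensted-Jensen, \emph{Discrete series for semisimple symmetric spaces}, Ann. of Math. 111 (1980).

\bibitem{GS} V. Guillemin and S. Sternberg, \emph{Geometric quantization and multiplicities of group representations}, Invent. Math. 67 (1982).

\bibitem{HL} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).

\bibitem{HO} B. Harris and Y. Oshima, \emph{On the asymptotic support of Plancherel measures for homogeneous spaces}, arXiv:2201.11293.

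\bibitem{He} H. He, \emph{On the Gan--Gross--Prasad conjecture for $U(p,q)$}, Invent. Math. 209 (2017).

\bibitem{HMSW} H. Hecht, D. Mili\v ci\'c, W. Schmid and J. Wolf, \emph{Localization and standard modules for real semisimple Lie groups I}, Invent. Math. 90 (1987).

\bibitem{Hel} S. Helgason, \emph{A duality for symmetric spaces with applications to group representations II}, Adv. Math. 22 (1976).

\bibitem{HSW} P. Hochs, Y. Song and Z. Wu, \emph{A geometric formula for multiplicities of $K$-types of tempered representations}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{Ki} A. A. Kirillov, \emph{Unitary representations of nilpotent Lie groups}, Uspekhi Mat. Nauk 17 (1962).

\bibitem{Ko} T. Kobayashi, \emph{Discrete decomposability of the restriction of $A_{\mathfrak q}(\lambda)$ with respect to reductive subgroups and its applications}, Invent. Math. 117 (1994).

\bibitem{Kr} P. B. Kronheimer, \emph{A hyper-K\"ahlerian structure on coadjoint orbits of a semisimple complex group}, J. London Math. Soc. 42 (1990).

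\bibitem{MO} K. Maeda and Y. Oshima, \emph{Square integrability of regular representations on reductive homogeneous spaces}, arXiv:2601.02188.

\bibitem{Ma} M. Mayrand, \emph{Kempf--Ness type theorems and Nahm equations}, J. Geom. Phys. 136 (2019).

\bibitem{MN} K. McGerty and T. Nevins, \emph{Compatibility of $t$-structures for quantum symplectic resolutions}, Duke Math. J. 165 (2016).

\bibitem{MS} E. Meinrenken and R. Sjamaar, \emph{Singular reduction and quantization}, Topology 38 (1999).

\bibitem{NV} P. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).

\bibitem{P03} P.-E. Paradan, \emph{$\mathrm{Spin}^c$-quantization and the $K$-multiplicities of the discrete series}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003).

\bibitem{P15} P.-E. Paradan, \emph{Quantization commutes with reduction in the non-compact setting: the case of holomorphic discrete series}, J. Eur. Math. Soc. 17 (2015), arXiv:1201.5451.

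\bibitem{P19} P.-E. Paradan, \emph{Kirillov's orbit method: the case of discrete series representations}, Duke Math. J. 168 (2019), arXiv:1709.00922.

\bibitem{Re} J. Repka, \emph{Tensor products of unitary representations of $SL_2(\R)$}, Amer. J. Math. 100 (1978).

\bibitem{SaV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem{SV} W. Schmid and K. Vilonen, \emph{Hodge theory and unitary representations of reductive Lie groups}, arXiv:1206.5547.

\bibitem{Te} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).

\bibitem{Ve} M. Vergne, \emph{Instantons et correspondance de Kostant--Sekiguchi}, C. R. Acad. Sci. Paris 320 (1995).

\bibitem{Wa} N. Wallach, \emph{Real reductive groups I}, Academic Press, 1988.

\end{thebibliography}
}

\end{document}
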